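# Restriction of the irreducible unitary representations of a semisimple Lie group to unipotent and split solvable subgroups

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The orbit method and the wave front cycle
3. Some properties of the cascade
4. Study of the coadjoint orbits
5. Representations
6. Reduced varieties and the multiplicity formula
7. The branching laws
8. Appendix

## 1. Introduction

Let $G$ be a connected linear semisimple Lie group, $H$ an algebraic subgroup and $\pi$ an irreducible unitary representation of $G$. The branching problem asks for the measure class $\mu_\pi$ and the multiplicity function $m_\pi$ in the decomposition
$$\pi|_H\cong\int_{\widehat H}^{\oplus}m_\pi(\tau)\,\tau\,d\mu_\pi(\tau).$$
Following Kobayashi [10], $\pi|_H$ is called *admissible* if it is a direct sum of irreducible representations with finite multiplicities.

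The orbit method suggests reading the answer from the projection $p_H:\mathfrak g^*\to\mathfrak h^*$. When the ambient group is exponential solvable, this works exactly. One projects the coadjoint orbit of $\pi$ and counts $H$-orbits in the fibres (Corwin–Greenleaf [3], Lipsman [14], Fujiwara [6]).

For semisimple groups, most work has concerned the discrete series, guided by a conjecture of Duflo. Paradan [22] treated admissible restrictions to reductive subgroups. Liu [15] treated the subgroups $AN$ and $MAN$ of $SU(2,1)$. For groups of Hermitian type, the restriction of the discrete series to $AN$ was studied by Rossi–Vergne [25], Rosenberg–Vergne [24] and Liu [16].

There are two obstacles to going further: the unitary dual of $G$ is hard to describe, and a general $\pi$ comes with no coadjoint orbit. Liu, Oshima and Yu [17] restricted all irreducible unitary representations of $\mathrm{Spin}(n,1)$ to $MAN$, using their classification. In higher rank, the main information on restrictions to unipotent subgroups comes from the theory of rank of Howe [9], Li [13] and Salmasian [27]. This theory shows that the representations of certain nilradicals which occur in $\pi$ all have the same size. For classical groups the rank has been related to the wave front set and the associated variety [8, 7].

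We show that the formula of the exponential case holds for **every** irreducible unitary representation of $G$, once the coadjoint orbit is replaced by the wave front cycle $\sum_i c_i[\mathcal O_i]$ of $\pi$. No classification is used.

Let $G=KAN$ be an Iwasawa decomposition and $P=MAN$ the minimal parabolic subgroup. Let $w_0$ be the longest element of the restricted Weyl group, and put
$$\mathfrak a_1=\{X\in\mathfrak a: w_0X=-X\},\qquad B=\exp(\mathfrak a_1)N.$$
Every connected unipotent subgroup of $G$ is conjugate into $B$. If $w_0=-1$, then $B=AN$, and the same is true of every connected split solvable algebraic subgroup. This case includes all groups with a discrete series and all groups of real rank one.

Write $T_\omega$ for the representation attached to a coadjoint orbit $\omega$ of an exponential group. Cardinalities are taken in $\{0,1,\dots,\infty\}$. Our results are the following.

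**1) (Theorem 7.2)** For every irreducible unitary $\pi$ and every connected algebraic subgroup $H$ conjugate into $B$,
$$\pi|_H\cong\int^\oplus_{\mathfrak h^*/H}m_\pi(\omega)\,T_\omega\,d\mu_\pi(\omega),\qquad m_\pi(\omega)=\sum_i c_i\,\#\big((\mathcal O_i\cap p_H^{-1}(\omega))/H\big).\tag{1.1}$$
Here $\mu_\pi$ is the image of the Liouville measure class on $\bigcup_i\mathcal O_i$. In particular, by [28], $\pi|_H$ depends only on the associated cycle of the Harish-Chandra module of $\pi$.

**2) (Theorems 5.3 and 7.1)** The restriction $\pi|_N$ is carried by a single family of orbits, indexed by a part of Kostant's cascade. This extends purity of rank to the whole cascade. We determine which members of the family occur, and with what multiplicity.

**3) (Theorem 7.3)** $\pi|_P$ has finite length if and only if $P$ has an open orbit in $\bigcup_i\mathcal O_i$.

**4) (Theorem 7.4)** $\pi|_{AN}$ is admissible if and only if $AN$ has an open orbit in $\bigcup_i\mathcal O_i$. Its length is then the number of these open orbits, counted with the weights $c_i$.

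Results 3) and 4) need no hypothesis on $w_0$. Formula (1.1) can fail for $H=AN$ when $w_0\ne-1$; see §7.4. We do not determine the individual constituents of $\pi|_P$.

**Remarks on the method.** The cascade is Kostant's [11], and towers of Heisenberg groups are used in [27, 29]. The eigenvalue bound of Lemma 3.1(v) is known for complex algebras from Panyushev [21]. The operator calculus is an elementary part of that of Nelson and Venkatesh [20]. Conjugating by a cocharacter, in order to compare a multiplicity with the character near $1$, goes back to $p$-adic work such as Mœglin–Waldspurger [18]. Lemma 6.4 is an analogue of the stable integrals of Lapid and Mao [12].

## 2. The orbit method and the wave front cycle

The Liouville measure of a coadjoint orbit $\mathcal O$ of dimension $2d$, with symplectic form $\varpi$, is $\mathrm{vol}_{\mathcal O}=|(\varpi/2\pi)^d/d!|$. Enveloping algebras are complex.

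**Exponential groups** (see [2, 4]). Let $H$ be exponential, $\eta\in\mathfrak h^*$, and $\mathfrak r$ a subalgebra with $\eta([\mathfrak r,\mathfrak r])=0$. If $\operatorname{Ind}_{\exp\mathfrak r}^He^{i\eta}$ is irreducible, it is the representation $T_\eta=T_{H\eta}$. For nilpotent $H$ we also use Kirillov's character formula and the Plancherel formula. In that case the centre of $\mathcal U(\mathfrak h)$ is identified with the algebra of invariant polynomials on $\mathfrak h^*$, by letting $z(\eta)$ be the scalar by which $z$ acts in $T_\eta$.

**Theorem 2.1** ([3, 14, 6]). *Let $\mathcal O$ be a coadjoint orbit of an exponential group and $H$ a connected subgroup. Then $T_{\mathcal O}|_H$ is given by (1.1), with $[\mathcal O]$ in place of $\sum c_i[\mathcal O_i]$.*

**The wave front cycle.** From now on $(\pi,\mathcal H)$ is an irreducible unitary representation of $G$. Let $\mathfrak e\subset\mathfrak g$ be a subspace and $a$ a Schwartz function on $\mathfrak e^*$, also viewed as a function on $\mathfrak g^*$. Write $a(\xi)=\int_{\mathfrak e}\check a(X)e^{i\xi(X)}dX$ and put
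$$\mathrm{Op}(a)=\int_{\mathfrak e}\check a(X)\,\pi(\exp\hbar X)\,dX .$$
The parameter $\hbar>0$ will tend to $0$. Let $PW(\mathfrak e^*)$ be the space of those $a$ with $\check a\in C_c^\infty(\mathfrak e)$.

**Theorem 2.2.** *There are nilpotent coadjoint orbits $\mathcal O_i$, of dimension $2d$ and contained in a single complex orbit, and positive integers $c_i$, with the following properties. Put $\mathrm{vol}_\pi=\sum c_i\mathrm{vol}_{\mathcal O_i}$ and $\mathrm{WF}(\pi)=\bigcup\overline{\mathcal O_i}$.*

*(a) For $a\in PW(\mathfrak g^*)$, $\hbar^d\operatorname{tr}\mathrm{Op}(a)\to\int a\,d\mathrm{vol}_\pi$.*

*(b) If $a\in C_c^\infty(\mathfrak g^*\setminus \mathrm{WF}(\pi))$, then $\|\mathrm{Op}(a)\|\to0$.*

Part (a) is due to Barbasch and Vogan [1], and the integrality to Schmid and Vilonen [28]. Rossmann [26] showed that the $\mathcal O_i$ lie in one complex orbit, and that $\bigcup\overline{\mathcal O_i}$ is the wave front set of the character at $1$. Part (b) then follows from Howe [8, Theorems 1.4 and 1.8].

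Let $C_\hbar$ be a finite product of operators $-i\hbar\pi(X)$ and operators $\mathrm{Op}(a_j)$ with $a_j\in PW(\mathfrak e_j^*)$, where some $\mathfrak e_j$ equals $\mathfrak g$. Let $a$ be the product of the functions $\xi(X)$ and $a_j$. By the Campbell–Hausdorff formula, $C_\hbar=\mathrm{Op}(a_\hbar)$ with $\check a_\hbar\to\check a$ in $C_c^\infty(\mathfrak g)$.

Moreover $\mathrm{Op}(a)^*=\mathrm{Op}(\bar a)$ and $\|\mathrm{Op}(a)\|\le\|\check a\|_1$. Thus $\mathrm{Op}$ is a $*$-homomorphism from $L^1(\mathfrak g)$ to the $C^*$-algebra of bounded families of operators modulo families tending to $0$. Together with (a) and the Banach–Steinhaus theorem, this gives
$$\limsup\|C_\hbar\|\le\sup|a|,\qquad \hbar^d\|C_\hbar\|_{HS}^2\to\int|a|^2d\mathrm{vol}_\pi.\tag{2.1}$$
The first inequality also holds for $\mathrm{Op}(a)$ with $a$ any Schwartz function on $\mathfrak g^*$.

Let $u_\hbar$ be a bounded family of vectors. Along a subsequence, $\langle\mathrm{Op}(a)u_\hbar,u_\hbar\rangle\to\int a\,d\nu$ for a finite positive measure $\nu$ on $\mathfrak g^*$, which we call a *limit measure*. By (b), $\nu$ is carried by $\mathrm{WF}(\pi)$. For $g\in G$,
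$$\|\mathrm{Op}(a)\pi(g)u_\hbar\|^2\to\int|a(g\xi)|^2d\nu(\xi).\tag{2.2}$$
If $\|(-i\hbar\pi(X)-c)u_\hbar\|\to0$, then $\nu$ is carried by $\{\xi(X)=c\}$.

## 3. Some properties of the cascade

Let $\Delta$ be the restricted root system. A *flag* is a sequence of roots $\Sigma=(\beta_1,\dots,\beta_\ell)$, $\ell\ge0$, with the following property. Put $\Delta_0=\Delta$ and $\Delta_j=\Delta_{j-1}\cap\beta_j^\perp$. Then $\beta_j$ is the highest root of an irreducible component of $\Delta_{j-1}$. Each $\Delta_j$ is generated by simple roots. A *successor* of $\Sigma$ is a flag obtained by appending one root.

Let $\mathfrak v_j$ be the sum of the $\mathfrak g_\alpha$ with $\alpha\in\Delta_{j-1}$ and $\alpha(\beta_j^\vee)=1$. Put
$$\mathfrak v=\bigoplus_j\mathfrak v_j,\qquad \mathfrak z=\bigoplus_j\mathfrak g_{\beta_j},\qquad\mathfrak u=\mathfrak v\oplus\mathfrak z,$$
$$2r=\dim\mathfrak v,\qquad k=\dim\mathfrak z,\qquad d_\Sigma=r+k .$$
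Then $\mathfrak u$ is the nilradical of the standard parabolic subalgebra with Levi roots $\Delta_\ell$. Write $U=\exp\mathfrak u$ and $Z=\exp\mathfrak z$. We also use the following notation.

- $\mathfrak s$ is the semisimple algebra generated by the $\mathfrak g_\gamma$, $\gamma\in\Delta_\ell$, and $S$ is its analytic subgroup. The simple ideals of $\mathfrak s$ correspond to the components of $\Delta_\ell$. Put $N'=\exp(\mathfrak n\cap\mathfrak s)$, so that $N=N'U$.
- $\mathfrak a_\Sigma$ is the span of the $\beta_j^\vee$, and $\mathfrak a_0=\bigcap_j\ker\beta_j$.
- $D=M^0A_\Sigma$ and $Q=DU$.
- $Y=\prod_j(\mathfrak g_{\beta_j}^*\setminus\{0\})$. Each $y\in Y$ is extended by zero on $\mathfrak m+\mathfrak a$ and on the other root spaces.
- $h=\sum_j\beta_j^\vee$. The $j$-eigenspaces of $\operatorname{ad}h$ are written $\mathfrak g[j]$, $\mathfrak u[j]$, and so on. Note that $\mathfrak z\subset\mathfrak g[2]$.

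**Lemma 3.1.** *Let $y\in Y$.*

*(i) $\mathfrak g_{\pm\beta_j}$ commutes with $\mathfrak g_\gamma$ for $\gamma\in\Delta_j$. In particular $\mathfrak z$ is abelian and $S$ fixes $y$.*

*(ii) The form $y([\cdot,\cdot])$ is nondegenerate on each $\mathfrak v_j$.*

*(iii) There is a subspace $\mathfrak c\subset\mathfrak m+\mathfrak a_\Sigma$ such that $y([\cdot,\cdot])$ is a perfect pairing on $\mathfrak c\times\mathfrak z$. If $k=\ell$, one can take $\mathfrak c=\mathfrak a_\Sigma$.*

*(iv) $\mathfrak a_1=\mathfrak a_\Sigma\oplus(\mathfrak a_1\cap\mathfrak s)$.*

*(v) $\mathfrak g[j]\subset\mathfrak u$ for $j\ge3$.*

*Proof.* (i) A root $\beta_j\pm\gamma$ would lie in the component of $\beta_j$ in $\Delta_{j-1}$ and be longer than $\beta_j$, which is impossible.

(ii), (iii) The Killing form identifies $y|_{\mathfrak g_{\beta_j}}$ with a nonzero $F_j\in\mathfrak g_{-\beta_j}$. This element belongs to an $\mathfrak{sl}_2$-triple with neutral element $\beta_j^\vee$. In the Levi subalgebra with roots $\Delta_{j-1}$, the eigenspaces of $\beta_j^\vee$ for $1$ and $2$ are $\mathfrak v_j$ and $\mathfrak g_{\beta_j}$. So $\operatorname{ad}F_j$ is injective on $\mathfrak v_j$, which gives (ii). Also $(\operatorname{ad}F_j)^2:\mathfrak g_{\beta_j}\to\mathfrak g_{-\beta_j}$ is bijective. By (i), $\mathfrak c=\bigoplus_j[F_j,\mathfrak g_{\beta_j}]$ satisfies (iii).

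(iv) Let $w'$ be the longest element for $\Delta_\ell$. The product $s_{\beta_1}\cdots s_{\beta_\ell}w'$ makes every positive root negative, so it equals $w_0$. Its factors act on mutually orthogonal subspaces.

(v) Let $\alpha$ be a root of $\mathfrak u$. Bessel's inequality gives $\sum_j\alpha(\beta_j^\vee)\beta_j(\alpha^\vee)\le4$, hence $\sum_j|\alpha(\beta_j^\vee)|\le4$. At least one $\alpha(\beta_j^\vee)$ is positive, so $\alpha(h)\ge-2$ and $(-\alpha)(h)\le 2$. The roots in $\Delta_\ell$ vanish on $h$. ∎

By (iii), the connected components of $Y$ are the $D$-orbits. The stabilizers in $D$ lie in $M^0$, so they are compact.

## 4. Study of the coadjoint orbits

We describe in turn the generic orbits of $U$, the reduced varieties above them, and the flags adapted to a given orbit of $G$.

### 4.1. Generic orbits of $U$

**Proposition 4.1.** *The map $U/Z\times Y\to\mathfrak u^*$, $(n,y)\mapsto ny$, is a diffeomorphism onto an open set $\Omega=\Omega_\Sigma$. There is a nonzero real $U$-invariant polynomial $z_0$ which vanishes off $\Omega$, and whose products $z_1,\dots,z_k$ with the coordinates of the projection $\Omega\to Y$ are polynomials.*

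*Proof.* The space $\mathfrak g_{\beta_1}$ is central in $\mathfrak u$. If $\eta|_{\mathfrak g_{\beta_1}}\ne0$, Lemma 3.1(ii) gives a unique $X\in\mathfrak v_1$ such that $\exp(X)\eta$ vanishes on $\mathfrak v_1$. It depends rationally on $\eta$. The subgroup preserving this normalization is generated by $\mathfrak g_{\beta_1}$ and the $\mathfrak v_j+\mathfrak g_{\beta_j}$ with $j\ge2$.

Induction on $\ell$ proves the first assertion. It also shows that the projection is rational and that $\mathfrak u^*\setminus\Omega$ lies in a proper algebraic subset. So the polynomials which vanish off $\Omega$ and clear the denominators of the projection form a nonzero $U$-stable space. By Engel's theorem it contains a nonzero invariant. ∎

The same procedure gives the following. Let $\Sigma'=(\Sigma,\beta)$ be a successor, with nilradical $\mathfrak u'$, and let $\eta\in\mathfrak u'^*$ satisfy $\eta|_{\mathfrak u}\in Y$. Then
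$$\eta\in\Omega_{\Sigma'}\iff\eta|_{\mathfrak g_\beta}\ne0.\tag{4.1}$$

Fix Lebesgue measures on $\mathfrak v$ and $\mathfrak z$. They give a Haar measure $dn$ on $U$ and a dual measure $dy$ on $\mathfrak z^*$. Let $\mathrm{Pf}(y)$ be the absolute Pfaffian of $y([\cdot,\cdot])$ on $\mathfrak v$. Then $\mathrm{vol}_{Uy}$ is $(2\pi)^{-r}\mathrm{Pf}(y)$ times the quotient measure on $U/Z$. The Plancherel measure of $U$ is
$$d\mu(y)=(2\pi)^{-d_\Sigma}\mathrm{Pf}(y)\,dy,$$
which is homogeneous of degree $d_\Sigma$.

### 4.2. Reduced varieties

Let $\mathcal O$ be a coadjoint orbit of $G$ of dimension $2d$. For $y\in Y$ put
$$\mathcal O_y=\mathcal O\cap p_U^{-1}(y),\qquad R_y(\mathcal O)=\mathcal O_y/Z=(\mathcal O\cap p_U^{-1}(Uy))/U.$$
Suppose that $p_U(\xi)=y$. For $X\in\mathfrak m+\mathfrak a$, $V\in\mathfrak z$ and $n\in U$, we have
$$(n\exp(V)\xi)(X)=(n\xi)(X)+y([X,V]).\tag{4.2}$$
Indeed $\operatorname{Ad}(n^{-1})X-X\in\mathfrak u$, the element $\exp V$ fixes $y$, and $[V,[V,X]]=0$.

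By Lemma 3.1(iii), it follows that $U$ acts freely above $\Omega$, both in $\mathfrak g^*$ and in $\mathfrak q^*$. If $Y'$ is a small neighbourhood of $y$, then $\{\xi:p_U(\xi)\in Y',\ \xi|_{\mathfrak c}=0\}$ is a cross-section for the action of $U$ on $p_U^{-1}(UY')$.

**Proposition 4.2.** *The space $R_y(\mathcal O)$ is empty or a symplectic manifold of dimension $2(d-d_\Sigma)$. Its cardinality depends only on the component of $y$. If $d=d_\Sigma$, it is finite, and for Borel $F\ge0$,*
$$\int_{p_U^{-1}(\Omega)}F\,d\mathrm{vol}_{\mathcal O}=\int_Y\ \sum_{\xi\in R_y(\mathcal O)}\int_UF(n\xi)\,dn\,d\mu(y).\tag{4.3}$$

*Proof.* The first assertions follow from freeness and $D$-equivariance. A discrete semialgebraic set is finite.

Let $d=d_\Sigma$ and $\xi\in\mathcal O_y$. Then $T_\xi\mathcal O=\mathfrak v\xi\oplus\mathfrak z\xi\oplus E$, where $dp_U$ maps $E$ isomorphically onto $T_yY=\mathfrak z^*$. The space $\mathfrak v\xi$ is symplectically orthogonal to the other two. The space $\mathfrak z\xi$ is isotropic, and its pairing with $E$ is, up to sign, the canonical one. So the Liouville density is $(2\pi)^{-d}\mathrm{Pf}(y)\,dn\,dy$. ∎

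### 4.3. Adapted flags

Call $\Sigma$ *adapted* to $\mathcal O$ if the projection of $\mathcal O$ meets $\Omega_\Sigma$ but does not meet $\Omega_{\Sigma'}$ for any successor $\Sigma'$.

If $p_U(\mathcal O)$ meets $\Omega$, then it contains an open set, so $z_0\circ p_U$ is not identically zero on $\mathcal O$. Hence $p_U^{-1}(\Omega)$ is dense and conull in $\mathcal O$. By Zariski density, the same holds in every real orbit contained in the same complex orbit.

**Proposition 4.3.** *Let $\Sigma$ be adapted to $\mathcal O$ and let $y\in Y$. Every $\xi\in\mathcal O_y$ vanishes on $\mathfrak s$, and $S$ acts trivially on $R_y(\mathcal O)$.*

*Proof.* By (4.1), $\xi$ vanishes on $\mathfrak g_\beta$ for the highest root $\beta$ of each component of $\Delta_\ell$. The set $\mathcal O_y$ is $S$-stable, and the $S$-conjugates of these spaces span $\mathfrak s$. So the moment map of $S$ on $R_y(\mathcal O)$ is zero. ∎

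**Proposition 4.4.** *Let $\mathcal O$ be nilpotent and $\Sigma$ adapted to it. Then $P$ has an open orbit in $\mathcal O$ if and only if $d=d_\Sigma$. The group $AN$ has one if and only if $d=d_\Sigma$ and $k=\ell$.*

*Proof.* If $d=d_\Sigma$, the $Q$-orbits above $\Omega$ are open.

Conversely, suppose that $P$ has an open orbit. By Proposition 4.3, the stabilizer $M_yA_0$ of some $y$ has an open orbit in $R_y(\mathcal O)$. The Hamiltonians of the central subgroup $A_0$ are constant on this orbit, so $A_0$ acts trivially there and the orbit is compact. Its symplectic form is exact, because the cross-section embeds $R_y(\mathcal O)$ symplectically in the cone $\mathcal O$. So its dimension is zero.

Finally, $A$ has an open orbit in $Y$ exactly when $k=\ell$. ∎

## 5. Representations

The plan of this section is:

1) describe the part of $\pi|_U$ carried by $Y$;

2) extend the representations of $U$ to $S$;

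3) prove that, for a suitable flag, these extensions account for all of $\pi$.

### 5.1. The generic part of $\pi|_U$

Let $\rho_y$ be the representation of $U$ attached to $y$. Let $E$ be the projection-valued measure of $\pi|_U$ on $\mathfrak u^*/U\supset Y$. Since $D$ is transitive on each component of $Y$,
$$E(Y)\mathcal H\cong\int_Y^\oplus m(y)\,\rho_y\,dy,$$
with $m$ constant on components.

Let $Y_0$ be the component of a point $y_0$, and $D_0$ the stabilizer of $y_0$ in $D$. Mackey's theory gives
$$E(Y_0)\mathcal H\cong\operatorname{Ind}_{D_0U}^{Q}(\hat\rho\otimes\sigma),\qquad\dim\sigma=m(y_0).\tag{5.1}$$
Here $\hat\rho$ extends $\rho_{y_0}$, and $\sigma$ is trivial on $U$. Both are genuine representations once $D_0$ is replaced by a central extension by the circle. We realize (5.1) on functions $F$ on $D$, with $D$ acting by left translation and
$$(\pi(n)F)(x)=\rho_{y_0}(x^{-1}nx)F(x),\qquad n\in U.$$

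### 5.2. Extension to $S$

The group $S$ fixes $y$, and its universal cover $\tilde S$ is semisimple and simply connected. So $\rho_y$ has a unique unitary extension $\tilde\rho_y$ to $\tilde S\ltimes U$. By uniqueness and transport by $D$, it depends measurably on $y$. Put $A_S=\exp(\mathfrak a\cap\mathfrak s)$, and view $A_SN'$ as a subgroup of $\tilde S$.

**Lemma 5.1.** *Let $C\subset A_0N'$ be a connected subgroup.*

*(a) The representation $T_y$ of $CU$ extends $\rho_y$.*

*(b) If $C\subset A_SN'$, it equals $\tilde\rho_y|_{CU}$.*

*(c) If $C\subset N'$ and $\eta\in\mathrm{Lie}(C)^*$, then $T_{y+\eta}\cong\tilde\rho_y\otimes T_\eta$.*

*Proof.* Vergne's construction, applied to a chain of $AN$-stable ideals of $\mathfrak u$, gives a polarization $\mathfrak r$ at $y$ stable under $A_0N'$. The representation $\operatorname{Ind}_{C\exp\mathfrak r}^{CU}e^{iy}$ restricts to $\rho_y$. So it is irreducible and equals $T_y$. This proves (a), and shows that these extensions are compatible with restriction.

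For $C=A_SN'$, the two extensions differ by a character. It is trivial on $N'=[C,C]$. The classes of both restrictions to $A_SU$ are fixed by the normalizer of $A_S$ in $\tilde S$. So the character is invariant under the Weyl group of $S$, hence trivial. This proves (b).

For (c), induce in stages from $\exp(\mathfrak r')\exp(\mathfrak r)$, where $\mathfrak r'$ is a polarization at $\eta$. ∎

### 5.3. Purity

**Lemma 5.2.** *Assume $E(Y)=1$. Let $X\in\mathfrak a$, and let $b(s)\in\pi(U)''$ be a bounded measurable family. Suppose that*
$$\frac1T\int_0^Tb(s)\,\pi(\exp sX)\,ds$$
*converges weakly to one and the same projection $E_0\ne0$ as $T\to+\infty$ and as $T\to-\infty$. Suppose that $E_0$ commutes with $\pi(U)$ and $\pi(\exp\mathfrak c)$. Then for $\zeta\in\mathcal U(\mathfrak g)$, the relation $E_0\pi(\zeta)=0$ implies $\pi(\zeta)=0$.*

*Proof.* We show that $\mathcal K=\mathcal H^\infty\cap\ker E_0$ is $\mathfrak g$-stable. It is clearly stable under $\mathfrak c+\mathfrak u$.

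Let $u\in\mathcal U(\mathfrak g)^{\mathfrak u}$ satisfy $[X,u]=cu$, and let $v,w\in\mathcal H^\infty$. The identity $\langle buv,w\rangle=\langle bv,u^*w\rangle$ holds for $b\in\pi(U)$, hence for $b\in\pi(U)''$. Therefore
$$\langle b(s)\pi(\exp sX)uv,w\rangle=e^{cs}\langle b(s)\pi(\exp sX)v,u^*w\rangle .$$
If $c\ne0$, averaging in the direction where $e^{cs}\to0$ gives $E_0uv=0$. If $c=0$, averaging gives $\langle E_0uv,w\rangle=\langle E_0v,u^*w\rangle$. So $\mathcal K$ is stable under $\mathcal U(\mathfrak g)^{\mathfrak u}$.

By Lemma 8.1, for each $u\in\mathcal U(\mathfrak g)$ there is a nonzero $z$ in the centre of $\mathcal U(\mathfrak u)$ with $zu\mathcal K\subset\mathcal K$. Since $z(y)\ne0$ almost everywhere, $z$ is injective on $U$-smooth vectors. Hence $u\mathcal K\subset\mathcal K$.

Now $\mathcal K\supset\pi(\zeta)\mathcal H^\infty$. If $\pi(\zeta)\ne0$, then $\mathcal K$ contains a nonzero $K$-finite vector. By irreducibility it contains all of them, which contradicts $E_0\ne0$. ∎

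**Theorem 5.3.** *There is a flag $\Sigma$ such that $E(Y)=1$, the multiplicity functions of all its successors vanish, and*
$$\pi|_{\tilde S\ltimes U}\cong\int_Y^\oplus m(y)\,\tilde\rho_y\,dy .$$

*Proof.* The empty flag has $E(Y)=1$. Choose $\Sigma$ maximal with this property. For $g\in\tilde S$ put
$$\omega(g)=\int_Y^\oplus\tilde\rho_y(g)\otimes1\,dy\in\pi(U)'',\qquad\tilde\pi(g)=\omega(g)^{-1}\pi(g).$$
Then $\tilde\pi(g)$ commutes with $\pi(U)$, so $\tilde\pi$ is a unitary representation of $\tilde S$.

Let $\Sigma'=(\Sigma,\beta)$ be a successor, with group $U'$. Let $E_0$ be the projection onto the part of $\pi|_{U'}$ carried by the complement of $\Omega_{\Sigma'}$. It commutes with $\pi(P)$, and it is nonzero by maximality.

By Lemma 5.1(c) and (4.1), its range is the space of vectors fixed by $\tilde\pi(\exp\mathfrak g_\beta)$. By the Mautner phenomenon [19], this is the space fixed by the simple factor of $\tilde S$ containing $\exp\mathfrak g_\beta$. It is also the space fixed by $\tilde\pi(\exp\mathbb R\beta^\vee)$. By the mean ergodic theorem, Lemma 5.2 applies with $X=\beta^\vee$ and $b(s)=\omega(\exp sX)^{-1}$.

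Take for $\zeta$ the invariant $z_0$ of $\Sigma'$. Then $E_0\pi(\zeta)=0$, so $\pi(\zeta)=0$. As $\zeta$ is nonzero almost everywhere on $\Omega_{\Sigma'}$, this forces $E_0=1$. This holds for every successor, so $\tilde\pi$ is trivial. ∎

## 6. Reduced varieties and the multiplicity formula

**Theorem 6.1.** *For every flag and every $y\in Y$,*
$$m(y)=\sum_ic_i\,\#R_y(\mathcal O_i).$$

For the empty flag this follows at once from Theorem 2.2(a). Otherwise fix a component $Y_0$, and write $m$ and $\kappa$ for the two sides of the formula on $Y_0$. Choose $y_0\in Y_0$ with $z_0(y_0)\ne0$, and choose $\mathfrak c$ for $y_0$. For large $C$, the invariant polynomial
$$g=C\sum_{j=0}^k(z_j-z_j(y_0))^2$$
satisfies $\{g<1\}=UY'$, where $Y'$ is an arbitrarily small neighbourhood of $y_0$. We fix such a $C$.

We prove $m\ge\kappa$ by comparing Hilbert–Schmidt norms. For the reverse inequality we construct wave packets whose frequencies are $O(1/\hbar)$ in all directions of $\mathfrak g$.

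### 6.1. The inequality $m\ge\kappa$

Put $E_\hbar=E(\hbar^{-1}Y')$.

**Lemma 6.2.** *If $a\in C_c^\infty(p_U^{-1}(UY'))$, then $\|(1-E_\hbar)\mathrm{Op}(a)\|\to0$.*

*Proof.* Let $g_\hbar$ be the central element of $\mathcal U(\mathfrak u)$ acting in $T_\eta$ by $g(\hbar\eta)$. It is the symmetrization of $g$ in the variables $-i\hbar X$. For $a\in PW(\mathfrak g^*)$ and every $j$, (2.1) gives
$$\limsup\|(1-E_\hbar)\mathrm{Op}(a)\|\le\limsup\|\pi(g_\hbar)^j\mathrm{Op}(a)\|\le\sup|g^ja| .$$
The outer inequality extends to all Schwartz functions $a$ by density. Take $a$ as in the statement and let $j\to\infty$. ∎

Let $J(y)$ be the absolute determinant of the pairing $y([\cdot,\cdot])$ on $\mathfrak c\times\mathfrak z$. For $e\in PW(\mathfrak c^*)$ and $b\in PW(\mathfrak u^*)$ put
$$I=\|\check e\|_2^2\int_{Y'}\int_{Uy}|b|^2\,d\mathrm{vol}_{Uy}\,\frac{dy}{J(y)} .$$

**Lemma 6.3.** *If $m<\infty$, then $\hbar^{d_\Sigma}\|\mathrm{Op}(e)\mathrm{Op}(b)E_\hbar\|_{HS}^2\to mI$.*

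*Proof.* On a conic neighbourhood of $y_0$ use the measure $d\lambda=dy/J(y)$. It is invariant under dilations, and the differential at $0$ of $X\mapsto\exp(X)y$ carries $dX$ to $d\lambda$.

Let $\alpha$ be a function supported near $0$ in $\mathfrak c$, and put $\pi(\alpha)=\int\alpha(X)\pi(\exp X)dX$. Let $T=\int^\oplus T(y)$ be a decomposable operator supported in $\mathbb R_{>0}Y'$. By (5.1), $\pi(\alpha)T$ has a kernel. Its value at $(\exp(X)y,y)$ is $\alpha(X)T(y)$, multiplied by a unitary map between the fibres and a Jacobian factor. So
$$\|\pi(\alpha)T\|_{HS}^2=\iint|\alpha(X)|^2\,\|T(y)\|_{HS}^2\,j(X,y)\,dX\,d\lambda(y),$$
where $j$ is continuous, is homogeneous of degree $0$ in $y$, and satisfies $j(0,y)=1$.

Take $\alpha(X)=\hbar^{-k}\check e(X/\hbar)$ and $T=\mathrm{Op}(b)E_\hbar$. We have $\mathrm{Op}(b)^*\mathrm{Op}(b)=\mathrm{Op}(b_\hbar)$ with $b_\hbar\to|b|^2$ in the Schwartz space of $\mathfrak u^*$. Kirillov's formula gives
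$$\hbar^r\|T(y/\hbar)\|_{HS}^2=m\int_{Uy}b_\hbar\,d\mathrm{vol}_{Uy}\longrightarrow m\int_{Uy}|b|^2d\mathrm{vol}_{Uy},$$
uniformly for $y\in Y'$. ∎

Let $a\in PW(\mathfrak g^*)$ and $a'\in C_c^\infty(p_U^{-1}(UY'))$ both be bounded by $1$ in absolute value. By (2.1) and Lemma 6.2,
$$\|\mathrm{Op}(e)\mathrm{Op}(b)E_\hbar\|_{HS}\ge(1-o(1))\,\|\mathrm{Op}(e)\mathrm{Op}(b)\mathrm{Op}(a')\mathrm{Op}(a)\|_{HS}-o(\hbar^{-d/2}).$$
Approximate $a'$ uniformly by elements of $PW(\mathfrak g^*)$ and apply (2.1). Then let $a$ and $a'$ tend to $1$ on $p_U^{-1}(UY')$. We obtain
$$\liminf\ \hbar^d\|\mathrm{Op}(e)\mathrm{Op}(b)E_\hbar\|_{HS}^2\ge\int_{p_U^{-1}(UY')}|eb|^2d\mathrm{vol}_\pi.\tag{6.1}$$

We may assume that $\kappa>0$ and $m<\infty$. Then $d\ge d_\Sigma$, and the right side of (6.1) is positive for suitable $e$ and $b$. By Lemma 6.3 this forces $d=d_\Sigma$.

Now compute the right side by (4.3), integrating first over $Z$. By (4.2), the integral of $|e|^2$ over each coset $nZ$ is $(2\pi)^k\|\check e\|_2^2/J(y)$. So the right side equals $\kappa I$. Therefore $m\ge\kappa$.

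### 6.2. Averaging operators

Put $\mathfrak l=\mathfrak u[\ge2]$ and $L=\exp\mathfrak l$. Then $\chi=e^{iy_0}$ is a character of $L$. The group $\exp\mathfrak u[\ge1]$ preserves the affine space $y_0+\mathfrak l^\perp\subset\mathfrak u^*$. The orbit of $y_0$ under this group has dimension $\dim\mathfrak v[\ge1]=\dim\mathfrak v[\le1]$, so it is open in that space. It is also closed, being an orbit of a unipotent group. Hence
$$y_0+\mathfrak l^\perp\subset Uy_0.\tag{6.2}$$

For $t>0$ put $a_t=\exp((\log t)h)$ and $\delta_tn=a_tna_t^{-1}$. Let $t^\tau$ be the Jacobian of $\delta_t$ on $L$. For $\psi\in C_c^\infty(L)$ and $t\ge1$ define
$$I_t(\psi)=\int_L\psi(\delta_t^{-1}n)\,\chi(n)^{-1}\pi(n)\,dn,\qquad J_t(\psi;v,w)=\langle I_t(\psi)v,w\rangle .$$

Choose a basis $X_b\in\mathfrak g[j_b]$ of $\mathfrak g$ which contains bases of $\mathfrak l$ and $\mathfrak q$. For $X\in\mathfrak g[j]$ write
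$$\operatorname{Ad}(n^{-1})X=\sum_bP_b(n)X_b,\qquad P_X=\sum_{X_b\in\mathfrak l}y_0(X_b)P_b .$$
Then $P_b\circ\delta_t=t^{j_b-j}P_b$. Move $X$ past $\pi(n)$ and integrate by parts along the left invariant fields $X_b\in\mathfrak l$. On smooth vectors this gives
$$t^{j-2}X\,I_t(\psi)=i\,I_t(P_X\psi)-t^{-2}\sum_{X_b\in\mathfrak l}I_t\big(X_b(P_b\psi)\big)+\sum_{X_b\notin\mathfrak l}t^{j_b-2}I_t(P_b\psi)X_b.\tag{6.3}$$

In the last sum $j_b\le2$, by Lemma 3.1(v). If $X\in\mathfrak q$, then only $X_b\in\mathfrak q$ occur, so $j_b\le1$ in that sum, and (6.3) holds on $Q$-smooth vectors.

Consequently, for $X\in\mathfrak q[j]$ with $j\le1$:

> $(*)$ $J_t(P_X\psi;v,w)$ is a finite sum of terms $O(t^{-1})\,J_t(\psi';v',w')$. Here $\psi'$ is obtained from $\psi$ by a differential operator of order at most one, and $v',w'$ are obtained from $v,w$ by at most one derivative along $\mathfrak q$.

For these $X$ we have $P_X(n)=(ny_0)(X)$, with $y_0$ viewed in $\mathfrak q^*$. The group $L$ fixes $y_0|_{\mathfrak l}$, and the stabilizer of $y_0\in\mathfrak q^*$ in $U$ is trivial by §4.2. So the map $n\mapsto(P_X(n))_X$ is an immersion which vanishes only at $n=1$. Hence every $\psi$ with $\psi(1)=0$ is a finite sum $\sum P_X\psi_X$ with $\psi_X\in C_c^\infty(L)$.

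Put $A_t(\psi)=t^{-\tau/2}I_t(\psi)$.

**Lemma 6.4.** *There are a Sobolev norm $\|\cdot\|_{\mathfrak q}$ and a positive semidefinite form $\mathcal B$ on the $Q$-smooth vectors such that*
$$\|A_t(\psi)v\|\le C_\psi\|v\|_{\mathfrak q},\qquad\lim_{t\to\infty}\|A_t(\psi)v\|^2=\|\psi\|_2^2\,\mathcal B(v,v).$$

*Proof.* Trivially $|J_t(\psi;v,w)|\le t^\tau\|\psi\|_1\|v\|\|w\|$. Suppose that $\psi$ is supported in a fixed compact subset of $L\setminus\{1\}$. Write $\psi=\sum_XP_X\psi_X$ with $\psi_X=P_X\psi/\sum_{X'} P_{X'}^2$. Applying $(*)$ $p$ times, we get
$$|J_t(\psi;v,w)|\le C_p\,t^{\tau-p}\,\|\psi\|_{C^p}\|v\|_p\|w\|_p,\tag{6.4}$$
where $\|\cdot\|_p$ is the Sobolev norm of order $p$ for $\mathfrak q$.

Fix $\theta\in C_c^\infty(L)$ equal to $1$ near $1$, and put $\theta_1=\theta-\theta\circ\delta_2$. For arbitrary $\psi$, omitting $v$ and $w$ from the notation,
$$J_t(\psi)=J_1(\theta\cdot\psi\circ\delta_{1/t})+\sum_{j\ge1}J_{2^j}(\theta_1\cdot\psi\circ\delta_{2^j/t}).$$
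Only terms with $2^j=O(t)$ are nonzero. By (6.4) with $p=\tau+1$, they are $O(2^{-j}\|v\|_p\|w\|_p)$, uniformly in $t$. So $J_t(\psi)=O(\|v\|_p\|w\|_p)$. By dominated convergence,
$$J_t(\psi)\to\psi(1)\,\mathcal B,\qquad\text{where }\ \mathcal B=J_1(\theta)+\sum_{j\ge1}J_{2^j}(\theta_1).$$
Finally $\|A_t(\psi)v\|^2=J_t(\psi^**\psi;v,v)$. ∎

### 6.3. Wave packets

Fix $\psi$ with $\|\psi\|_2=1$ and $\int\psi\neq0$. For a $Q$-smooth vector $v$ put
$$u_\hbar(v)=\pi(a_t)^{-1}A_t(\psi)v,\qquad\hbar=t^{-2}.$$

**Lemma 6.5.** *Every limit measure $\nu$ of $u_\hbar(v)$ has total mass $\mathcal B(v,v)$ and is carried by $\mathrm{WF}(\pi)\cap p_U^{-1}(Uy_0)$.*

*Proof.* For $X\in\mathfrak g[j]$ we have $\hbar Xu_\hbar=\pi(a_t)^{-1}t^{j-2}XA_t(\psi)v$. If $X\in\mathfrak l$, then $P_X$ is the constant $y_0(X)$ and the last sum in (6.3) vanishes. So
$$\|(-i\hbar X-y_0(X))u_\hbar\|=O(\hbar).$$
Together with (6.2), this gives the assertion on the support.

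Suppose that $v\in\mathcal H^\infty$. No positive power of $t$ occurs on the right of (6.3). By Lemma 6.4, $\|\hbar Xu_\hbar\|=O(1)$ for every $X\in\mathfrak g$. Take $a\in PW(\mathfrak g^*)$ with $a(0)=1$, and put $a^R(\xi)=a(\xi/R)$. Then $\|\mathrm{Op}(a^R)u_\hbar-u_\hbar\|=O(1/R)$ uniformly in $\hbar$, so
$$\lim_{R\to\infty}\ \sup_{\hbar\le1}\|\mathrm{Op}(a^R)u_\hbar-u_\hbar\|=0.\tag{6.5}$$

The space $\mathcal H^\infty$ is dense in the Fréchet space of $Q$-smooth vectors [23, Theorem 1.3]. By the uniform bound of Lemma 6.4, (6.5) therefore holds for all $Q$-smooth $v$. Thus $\nu(\mathfrak g^*)=\lim_R\int a^Rd\nu=\lim\|u_\hbar\|^2=\mathcal B(v,v)$. ∎

We now use the model (5.1). Let $\mathfrak c_0\subset\mathfrak c$ be any sufficiently small ball about $0$. Let $\varphi\in C_c^\infty(\mathfrak c_0,\hat\rho^\infty)$, and let $w$ be a $D_0$-finite vector of $\sigma$. Denote by $\varphi\otimes w$ the element $F$ of (5.1) which is supported in $\exp(\mathfrak c_0)D_0$ and satisfies $F(\exp X)=\varphi(X)\otimes w$.

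The span $\mathcal D$ of these vectors consists of $Q$-smooth vectors and is $\mathfrak q$-stable. The group $U$ acts on the factor $\varphi$ alone.

**Lemma 6.6.** *There is a $\varphi$ such that $\mathcal B(\varphi\otimes w,\varphi\otimes w)=\|w\|^2$ for all $w$.*

*Proof.* We may assume $m>0$. For given $\varphi$, the left side is a multiple of $\|w\|^2$. By the Cauchy–Schwarz inequality, it suffices to show that $\mathcal B$ does not vanish on $\mathcal D\times\mathcal D$.

Suppose that it does. For $v,v'\in\mathcal D$, (6.4) gives
$$J_t(\theta;v,v')=-\sum_{j\ge1}J_{2^jt}(\theta_1;v,v')=O(t^{-\infty}).$$
Every test function is a multiple of $\theta$ plus a sum $\sum P_X\psi_X$. Iterating $(*)$, we find $J_t(\psi';v,v')=O(t^{-\infty})$ for all $\psi'$. By (6.3), every $\mathfrak q$-Sobolev norm of $I_t(\psi)v$ is then $O(t^{-\infty})$.

Adding a Lagrangian subspace of $\mathfrak u[1]$ to $\mathfrak l$ gives a polarization at $y_0$. In the corresponding model of $\rho_{y_0}$, evaluation at $1$ is a nonzero continuous $(L,\chi)$-equivariant functional $\epsilon$ on the smooth vectors. It is nonzero on the dense subspace $\hat\rho^\infty$.

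For a nonzero $D_0$-finite $w$, put $\Lambda(F)=(\epsilon\otimes\langle\cdot,w\rangle)(F(1))$. This functional is nonzero on $\mathcal D$. By Sobolev's inequality on $D$, it is bounded by a $\mathfrak q$-Sobolev norm. But $\Lambda(I_t(\psi)v)=t^\tau(\int\psi)\Lambda(v)$, a contradiction. ∎

### 6.4. The inequality $m\le\kappa$

We may assume $m>0$. Let $m'$ be an integer with $1\le m'\le m$, and let $w_1,\dots,w_{m'}$ be orthonormal $D_0$-finite vectors of $\sigma$. With $\varphi$ as in Lemma 6.6, put $u^j_\hbar=u_\hbar(\varphi\otimes w_j)$. Along a subsequence, these families have limit measures $\nu_j$. By Lemma 6.5, they are probability measures on $\mathrm{WF}(\pi)\cap p_U^{-1}(Uy_0)$.

Since $UY_0$ is open, some $\mathcal O_i$ meets $p_U^{-1}(UY_0)$. So $\kappa>0$ and $d\ge d_\Sigma$. If $d>d_\Sigma$, then $\kappa=\infty$ and we are done. Assume $d=d_\Sigma$.

In the decomposition over $(Y,\mu)$ we have $u_\hbar^j(y)=\phi(y)\otimes w_j(y)$, with the $w_j(y)$ orthonormal. The Plancherel formula for $U$ and Bessel's inequality give, for $v\in\mathcal H$,
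$$\sum_j\int_U|\langle v,\pi(n)u^j_\hbar\rangle|^2dn\le\int_Y\|v(y)\|^2\,\|\phi(y)\|^2d\mu(y).\tag{6.6}$$
Here $\|\phi(y)\|^2d\mu(y)$ is the common spectral measure of the $u_\hbar^j$. The same inequality holds for the translates $\pi(x)u^j_\hbar$, $x\in D$, with the translated spectral measure.

Let $\gamma(x)$ be the factor by which $x\in D$ multiplies $\mu$-volumes, and put $\gamma(xy_0)=\gamma(x)$. Normalize $dx$ so that $x\mapsto xy_0$ carries $\gamma(x)dx$ to $\mu|_{Y_0}$. Then $x\mapsto xy$ carries it to $\gamma(y)^{-1}\mu|_{Y_0}$. Also $\gamma(y/\hbar)=\hbar^{-d}\gamma(y)$.

The spectral measure of $u_\hbar^j$ is carried by $\hbar^{-1}\exp(\mathfrak c_0)y_0$. Given $\varepsilon>0$, we may take $\mathfrak c_0$ so small that $\gamma^{-1}\le(1+\varepsilon)\hbar^d$ on this set. Integrating (6.6) over the translates, we get
$$\sum_j\int_D\int_U|\langle v,\pi(nx)u_\hbar^j\rangle|^2\,dn\,\gamma(x)dx\le(1+\varepsilon)\,\hbar^d\,\|u^1_\hbar\|^2\|v\|^2 .$$

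Let $a\in PW(\mathfrak g^*)$. Apply this inequality to the images under $\mathrm{Op}(a)^*$ of an orthonormal basis, and sum. By (2.1), (2.2) and Fatou's lemma,
$$\sum_j\int_D\int_U\int F(nx\xi)\,d\nu_j(\xi)\,dn\,\gamma(x)dx\le(1+\varepsilon)\int F\,d\mathrm{vol}_\pi\tag{6.7}$$
for $F=|a|^2$. As $\mathrm{vol}_\pi$ is tempered, Fatou's lemma extends this to $a\in C_c^\infty(\mathfrak g^*)$. So (6.7) is an inequality between Radon measures, and it holds for all Borel $F\ge0$.

Using the cross-section of §4.2, choose $F$ such that $\xi\mapsto\int_UF(n\xi)dn$ is the indicator function of $p_U^{-1}(UY')$. The left side of (6.7) is then $m'\mu(Y')$. By (4.3), the right side is $(1+\varepsilon)\kappa\,\mu(Y')$. Hence $m'\le\kappa$, and Theorem 6.1 is proved. ∎

## 7. The branching laws

From now on $\Sigma$ is the flag of Theorem 5.3.

### 7.1. Restriction to $N$ and to $B$

**Theorem 7.1.** *The flag $\Sigma$ is adapted to every $\mathcal O_i$. With $m(y)=\sum_ic_i\,\#R_y(\mathcal O_i)$, we have*
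$$\pi|_N\cong\int_Y^\oplus m(y)\,T_y\,dy,\qquad\pi|_B\cong\int_{Y/A_\Sigma}^\oplus m(y)\,T_y\,dy .$$
*Here $y$ is viewed in $\mathfrak n^*$ and in $\mathfrak b^*$ respectively.*

*Proof.* By Theorems 5.3 and 6.1, some $\mathcal O_i$ has points above $\Omega_\Sigma$, and none has points above $\Omega_{\Sigma'}$ for a successor $\Sigma'$. The $\mathcal O_i$ lie in one complex orbit, so $\Sigma$ is adapted to all of them by §4.3.

By Lemma 3.1(iv), $B=A_\Sigma\ltimes B'U$, where $B'=\exp(\mathfrak a_1\cap\mathfrak s)N'$. By Theorem 5.3 and Lemma 5.1, the restrictions of $\pi$ to $N$ and to $B'U$ have the form $\int_Y m(y)T_y\,dy$.

The space $Y$ is the product of $A_\Sigma$ with a product of spheres. The imprimitivity theorem therefore gives
$$\pi|_B\cong\int^\oplus_{Y/A_\Sigma}m(y)\operatorname{Ind}_{B'U}^BT_y\,dy .$$
These induced representations are irreducible, because $A_\Sigma$ acts freely on $Y$. They are induced from characters $e^{iy}$, so they are the representations $T_y$ of $B$. ∎

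### 7.2. Restriction to subgroups of $B$

**Theorem 7.2.** *Formula (1.1) holds for every irreducible unitary representation $\pi$ of $G$ and every connected algebraic subgroup $H$ conjugate into $B$.*

*Proof.* We may assume $H\subset B$. For an $H$-stable semialgebraic submanifold $X$ of $\mathfrak g^*$ or $\mathfrak b^*$, put
$$\mathcal Q(X)=\int^\oplus_{X/H}T_{p_H(x)}\,dx,$$
the measure class being the image of the Lebesgue class. By §8.2, Theorem 2.1 says that $T_{\mathcal O}|_H\cong\mathcal Q(\mathcal O)$ for each coadjoint orbit $\mathcal O$ of $B$. Likewise, since the sets $p_H(\mathcal O_i)$ all have the same dimension, (1.1) is equivalent to $\pi|_H\cong\bigoplus_ic_i\mathcal Q(\mathcal O_i)$.

For a component $Y_0\ni y$ of $Y$, let $W=Qy\subset\mathfrak b^*$. This is a connected $B$-stable manifold with $W/B=Y_0/A_\Sigma$. By Theorem 7.1 and Fubini's theorem,
$$\pi|_H\cong\bigoplus_Wm(y)\,\mathcal Q(W).$$

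Fix $i$ and $W$. Put $X=\mathcal O_i\cap p_U^{-1}(UY_0)$ and $n=\#R_y(\mathcal O_i)$. As $Y_0$ varies, the sets $X$ fill $\mathcal O_i$ up to a null set. So it suffices to prove that $\mathcal Q(X)\cong n\,\mathcal Q(W)$, and we may assume $n>0$.

By Proposition 4.3 and (4.2), $p_B$ maps $X$ onto $W$. It is a submersion by $Q$-equivariance. The $B$-orbits of $X$ above $By$ are parametrized by $R_y(\mathcal O_i)$. By (8.1),
$$\mathcal Q(X)\cong\int^\oplus_{W/H}l(w)\,T_{p_H(w)}\,dw,\qquad l\ge1 .$$
There are three cases.

*First case: $n=\infty$.* Then $R_y(\mathcal O_i)$ has positive dimension, so $l=\infty$.

*Second case: $\mathcal Q(W)$ has infinite multiplicity almost everywhere.* Then $\mathcal Q(X)$ and $n\,\mathcal Q(W)$ are both isomorphic to $\mathcal Q(W)$.

*Remaining case.* Now $n<\infty$, and by §8.2, $T_wW\cap\ker p_H\subset\mathfrak hw$ for almost all $w$. Fix such a $w$. Its stabilizer $B_w$ is connected, being algebraic and torsion free. So the fibre $X_w$ has $n$ components, each of them a $B_w$-orbit.

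For $\xi\in X_w$, taking symplectic orthogonals in $T_\xi\mathcal O_i$, we have
$$(\mathfrak h\xi)^\perp=\ker dp_H\subset\mathfrak h\xi+\ker dp_B=\mathfrak h\xi+\mathfrak b_w\xi\subset\mathfrak b\xi .$$
Hence $T_\xi X_w=(\mathfrak b\xi)^\perp\subset\mathfrak h\xi$, which means that $T_\xi X_w=\mathfrak h_w\xi$. So all $H_w$-orbits in $X_w$ are open. As $H_w\subset B_w$, they are the components of $X_w$. Thus $l(w)=n$. ∎

### 7.3. The subgroups $P$ and $AN$

**Theorem 7.3.** *The following are equivalent:*

*(i) $P$ has an open orbit in one, equivalently in each, of the $\mathcal O_i$;*

*(ii) $\pi|_N$ has finite multiplicities;*

*(iii) $\pi|_P$ is a finite sum of irreducible representations.*

*Proof.* By Proposition 4.4 and Theorem 7.1, both (i) and (ii) are equivalent to $d=d_\Sigma$.

By Mackey's theory for the normal subgroup $N$,
$$\pi|_P\cong\bigoplus_{y\in Y/MA}\operatorname{Ind}_{M_yA_0N}^P(\hat T_y\otimes\sigma_y).$$
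This is a finite sum. Here $\hat T_y$ is a projective extension of $T_y$, and $\sigma_y$ is a projective representation of $M_yA_0$ of dimension $m(y)$. The length of $\pi|_P$ is the sum of the lengths of the $\sigma_y$.

By Lemma 5.1(a), $\sigma_y$ can be taken genuine on $A_0$. The operators of $A_0$ commute with those of $M_y$, since a compact group has no nontrivial homomorphism to $\widehat{A_0}$. So the irreducible representations with this cocycle are finite-dimensional. Hence (iii) is equivalent to (ii). ∎

**Theorem 7.4.** *The restriction $\pi|_{AN}$ is admissible if and only if $AN$ has an open orbit in one, equivalently in each, of the $\mathcal O_i$. In that case there are pairwise inequivalent irreducible representations $\tau_y$, indexed by the finite set $Y/A$, such that*
$$\pi|_{AN}\cong\bigoplus_{y\in Y/A}m(y)\,\tau_y,\qquad\sum_{y\in Y/A}m(y)=\sum_ic_i\,\#\{\text{open }AN\text{-orbits in }\mathcal O_i\}.$$

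*Proof.* An irreducible subrepresentation of $\pi|_{AN}$ is carried by one $A$-orbit in $Y$, which must have positive measure. So either condition implies $k=\ell$, and we assume this. Then
$$\pi|_{AN}\cong\bigoplus_{y\in Y/A}\operatorname{Ind}_{A_0N}^{AN}(T_y\otimes\sigma_y),$$
where $\sigma_y$ is a unitary representation of $A_0$ of dimension $m(y)$.

We claim that if $\sigma_y$ contains a character $\lambda$, then it is a multiple of $\lambda$. Let $X\in\mathfrak a_0$. Realize the summand for $y$ on $L^2(A_\Sigma)\otimes T_y\otimes\sigma_y$. On this summand put
$$b(s)=\lambda(\exp sX)^{-1}\big(1\otimes T_y(\exp sX)^{-1}\otimes1\big),$$
and put $b(s)=0$ on the others. Then $b(s)\in\pi(U)''$. Lemma 5.2 applies with $\mathfrak c=\mathfrak a_\Sigma$, and $E_0$ is the projection given by the eigenspace $d\sigma_y(X)=d\lambda(X)$.

Take $z$ and $w$ as in Lemma 8.1. Then $z(y)\ne0$, and $zX-w$ acts in $T_y$ by a scalar. So for a suitable constant $c$, the element $\zeta=zX-w-cz$ acts on smooth vectors of the summand by
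$$(\zeta F)(a)=z(ay)\,\big(d\sigma_y(X)-d\lambda(X)\big)F(a),\qquad a\in A_\Sigma .$$
Thus $E_0\pi(\zeta)=0$, and therefore $\pi(\zeta)=0$. This proves the claim.

It follows that $\pi|_{AN}$ is admissible if and only if all $m(y)$ are finite, that is, if and only if $d=d_\Sigma$. Proposition 4.4 gives the criterion. When $d=d_\Sigma$, the open $AN$-orbits of $\mathcal O_i$ above $UAy$ are parametrized by $R_y(\mathcal O_i)$, which gives the count. ∎

### 7.4. Examples

**The group $SU(2,1)$.** Here $B=AN$. For infinite-dimensional $\pi$, the flag has one root and $d_\Sigma=2$. The two components of $Y$ give the two discrete series $T_\pm$ of $AN$.

Each of the two minimal nilpotent orbits $\mathcal O_\pm$ has one reduced point over one component of $Y$ and none over the other. So a wave front cycle $c_+[\mathcal O_+]+c_-[\mathcal O_-]$ gives $\pi|_{AN}\cong c_+T_+\oplus c_-T_-$. The regular orbit has dimension $6$ and lies over both components, so it gives $\infty T_+\oplus\infty T_-$. This agrees with the results of [15] for the discrete series.

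**The groups $\mathrm{Spin}(n,1)$.** Every nonzero nilpotent orbit has $d=d_\Sigma=n-1$. So Theorem 7.3 recovers the finiteness of $\pi|_P$ found in [17].

**The group $SL_3(\mathbb R)$.** Here $w_0\ne-1$. The representations induced from the unitary characters of a maximal parabolic subgroup all have the same wave front cycle. Their restrictions to $AN$ depend on the values of the character on $A_0=\{\operatorname{diag}(t,t^{-2},t):t>0\}$. So $B$ cannot be replaced by $AN$ in Theorem 7.2.

## 8. Appendix

### 8.1. On a localization of the enveloping algebra

Let $\mathcal Z$ be the centre of $\mathcal U(\mathfrak u)$. Let $\mathcal A\subset\mathcal U(\mathfrak g)$ be the subalgebra generated by $\mathfrak c$, $\mathfrak u$ and $\mathcal U(\mathfrak g)^{\mathfrak u}$.

**Lemma 8.1.** *For every $u\in\mathcal U(\mathfrak g)$ there is a nonzero $z\in\mathcal Z$ with $zu\in\mathcal A$. For every $X\in\mathfrak a_0$ there are $z\in\mathcal Z\setminus\{0\}$ and $w\in\mathcal U(\mathfrak u)$, of the same $\mathfrak a$-weight, such that $zX-w$ commutes with $\mathfrak u$.*

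*Proof.* Every element of $\mathcal U(\mathfrak g)$ lies in a member of a chain of finite-dimensional spaces $0=V_0\subset V_1\subset\cdots$ with $[\mathfrak u,V_j]\subset V_{j-1}$. Then $[\mathcal U(\mathfrak u),V_j]\subset V_{j-1}\mathcal U(\mathfrak u)$. So the elements of $\mathcal Z$ are locally ad-nilpotent, and $\mathcal Z\setminus\{0\}$ is an Ore set in $\mathcal U(\mathfrak g)$ and in $\mathcal A$.

Let $\mathcal R\supset\mathcal W\supset\mathbb F$ be the localizations of $\mathcal U(\mathfrak g)\supset\mathcal U(\mathfrak u)\supset\mathcal Z$. By Proposition 4.1, $\mathbb F=\mathbb C(y_1,\dots,y_k)$ is the field of rational functions on $Y$. By [5, §4.7], $\mathcal W$ is a Weyl algebra over $\mathbb F$, with generators $p_i,q_i$. Since $[\mathcal W,V_j]\subset V_{j-1}\mathcal W$, the commuting derivations $\operatorname{ad}y_j$, $\operatorname{ad}p_i$ and $\operatorname{ad}q_i$ are locally nilpotent on $\mathcal R$.

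We use the following fact. Suppose that $\partial_j$ are commuting locally nilpotent derivations of a complex algebra, and that $\partial_it_j=\delta_{ij}$ for some elements $t_j$. Then the algebra is generated by the $t_j$ and the common kernel of the $\partial_j$. Indeed, if $x$ is killed by all $\partial^\alpha$ with $|\alpha|>n$, then $x-\sum_{|\alpha|=n}(\partial^\alpha x)t^\alpha/\alpha!$ is killed by all $\partial^\alpha$ with $|\alpha|\ge n$.

By Lemma 3.1(iii), $\mathfrak c$ spans the derivations of $\mathbb F$ over $\mathbb F$. So the fact applies to the $\operatorname{ad}y_j$ on $\mathcal R$, with $t_j\in\mathbb F\mathfrak c$. It then applies to the $\operatorname{ad}p_i$ and $\operatorname{ad}q_i$ on the commutant of $\mathbb F$. Hence $\mathcal R$ is generated by $\mathfrak c$, $\mathcal W$ and $\mathcal R^{\mathfrak u}$. In other words, $\mathcal R$ is the localization of $\mathcal A$, which is the first assertion.

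For $X\in\mathfrak a_0$, $\operatorname{ad}X$ is an $\mathbb F$-linear derivation of the Weyl algebra $\mathcal W$, so it is inner [5, §4.6]. Clearing denominators and taking a weight component gives $z$ and $w$. ∎

### 8.2. On direct integrals over orbit spaces

Let $H$ be a connected algebraic subgroup of $B$. Let $f:X\to X'$ be an equivariant, analytic and semialgebraic map of $H$-manifolds, with $X$ connected.

We use Rosenlicht's theorem and the generic triviality of semialgebraic maps. After deleting from $X$ a closed $H$-stable set of smaller dimension, $X/H\to f(X)/H$ is a submersion of manifolds. Its fibres have dimension
$$e=\dim\ker df_x-\dim(\ker df_x\cap\mathfrak hx),$$
for generic $x$. Disintegrating the Lebesgue class, we obtain, for any measurable field $\tau$ of representations on $X'/H$,
$$\int^\oplus_{X/H}\tau_{f(x)}\,dx\cong\int^\oplus_{f(X)/H}l(x')\,\tau_{x'}\,dx'.\tag{8.1}$$
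If $e>0$, then $l=\infty$, and almost every fibre contains infinitely many orbits. If $e=0$, then $l(x')$ is the number of open $H_{x'}$-orbits in $f^{-1}(x')$, which is finite.

Suppose now that $X$ is a coadjoint orbit, $f=p_H$ and $e=0$. By Sard's theorem, for almost every $x'$ the rank of $df$ is maximal at every $x\in f^{-1}(x')$. For a moment map this rank equals $\dim Hx$. So all the orbits $H_{x'}x$ have the same dimension $\dim Hx-\dim Hx'$, and all of them are open in the fibre.

Thus, for a coadjoint orbit $X$ and whatever the value of $e$, we have $l(x')=\#(f^{-1}(Hx')/H)$ almost everywhere.
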